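\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\title{Finding a centerpoint in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\HH}{\mathcal{H}}
\newcommand*{\one}{\mathbf{1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\maketitle

\begin{abstract}
By a theorem of Rado from 1947, every set $S$ of $n$ points in $\R^d$
has a \emph{centerpoint}: a point $x$ such that each closed halfspace
containing $x$ contains at least $n/(d+1)$ points of $S$. It has been a
long-standing question whether such a point can be found in time
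polynomial in both $n$ and $d$. The best previous polynomial-time
algorithm falls short of Rado's bound by a factor of about two.

We give a randomized algorithm that always returns a centerpoint, and
whose expected running time is polynomial in the bit length of the
input. It also returns a proof that its output is a centerpoint,
although recognizing centerpoints is coNP-complete.

With high probability, the centerpoint we find lies in at least
$\bigl(n/(2.2(d+1))\bigr)^{d+1}$ of the simplices spanned by $S$.
Examples of Bukh, Matou\v{s}ek and Nivasch show that the constant $2.2$
cannot be replaced by a number below $1$, and that an arbitrary
centerpoint can be worse by a factor superexponential in $d$.
\end{abstract}

\section{Introduction}

Let $S=\{a_1,\dots,a_n\}$ be a collection of points in $\R^d$, with
repetitions allowed. The \emph{depth} of a point $x\in\R^d$ is the
smallest number of points of $S$ in a closed halfspace that contains $x$.
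The following result is the standard substitute for the median in higher
dimensions:

\begin{theorem}[Rado \cite{rado}]\label{t:rado}
For every collection of $n$ points in $\R^d$, some point of $\R^d$ has
depth at least $n/(d+1)$.
\end{theorem}

A point of this depth is a \emph{centerpoint} of $S$. The bound is best
possible, as one sees by placing equally many points at each vertex of a
simplex. This paper is about computing a centerpoint when the dimension
is part of the input.

\paragraph{Exact algorithms.}
The usual proof of Theorem~\ref{t:rado}, through Helly's theorem, leads
to a linear program with about $n^d$ constraints. In the plane, linear
time suffices \cite{jm}, and for fixed $d\ge3$ Chan \cite{chan} finds a
deepest point in expected time $O(n^{d-1})$. For unbounded $d$, Teng
\cite{teng} showed that deciding whether a given point is a centerpoint
is coNP-complete. Meunier, Mulzer, Sarrabezolles and Stein \cite{mmss}
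placed the search problem in $\mathrm{PPAD}\cap\mathrm{PLS}$.

\paragraph{Approximation algorithms.}
Clarkson, Eppstein, Miller, Sturtivant and Teng \cite{cemst} found a
point of depth $\Omega(n/d^2)$ in randomized polynomial time; see
\cite{ms} for a deterministic quasipolynomial version and \cite{hj} for a
faster randomized one. Some thirty years later, Cherapanamjeri \cite{cher}
reached depth $\Omega(n/d)$. The recent paper \cite{forsterdec} reaches
depth about $n/(2(d+1))$ deterministically, and to our knowledge this is
the best previous guarantee.

\medskip
Our main result attains Rado's bound exactly:

\begin{theorem}\label{t:main}
There is a randomized algorithm that, given $d$ and $n$ points of $\Q^d$,
returns a rational centerpoint. The output is always correct, and the
expected running time is polynomial in the bit length of the input.
\end{theorem}

No general position assumption is made. Throughout the paper we write
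$D=d+1$. If $n\le D$, then $a_1$ is a centerpoint, so we assume $n>D$.

\subsection{Certifying depth by stabbed simplices}

By a \emph{simplex} we mean a $D$-element subset $T$ of
$[n]=\{1,\dots,n\}$. We say that $T$ \emph{contains} $x$ if
$x\in\conv\{a_j:j\in T\}$. Our algorithm avoids testing depth. It
produces instead many simplices with a common point that use the points
of $S$ almost evenly:

\begin{theorem}\label{t:cert}
There is a randomized algorithm that, given $n$ points of $\Q^d$ and a
rational $\varepsilon\in(0,1)$, returns a point $x\in\Q^d$ and a list of
simplices $T_1,\dots,T_N$ such that
\begin{itemize}
\item every $T_i$ contains $x$, and
\item every $j\in[n]$ belongs to at most $(D/n+\varepsilon)N$ members of
the list.
\end{itemize}
The expected running time is polynomial in the bit length of the input
and in $1/\varepsilon$.
\end{theorem}

Both conditions can be checked in polynomial time. They imply
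Theorem~\ref{t:main} as follows. Take $\varepsilon=1/n^2$, and suppose
that a closed halfspace containing $x$ contains $h$ points of $S$. It
contains a vertex of every $T_i$, so $h\,(D/n+1/n^2)\ge1$. This
inequality fails for $h\le(n-1)/D$, and hence $h\ge n/D$.

\subsection{Centerpoints and the First Selection Lemma}

B\'ar\'any's First Selection Lemma \cite{barany} provides, for fixed $d$,
a point contained in $c_dn^{d+1}-O(n^d)$ simplices, where $c_d>0$. Wagner
\cite{wagner} showed that every centerpoint will do, with the constant
$(d^2+1)/(D!\,D^D)$, and Gromov \cite{gromov} obtained the better constant
$2d/(D\cdot D!^2)$ by a topological argument.

Bukh, Matou\v{s}ek and Nivasch \cite{bmn} proved two complementary
results. First, there are sets for which no point lies in more than
$(n/D)^D+O(n^d)$ simplices. Second, Wagner's constant is the right one for
the worst centerpoint of the worst set. So an algorithm that finds a
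centerpoint need not be a good algorithm for the First Selection Lemma.
Ours turns out to be within a constant factor per dimension of the upper
bound:

\begin{theorem}\label{t:sel}
With probability at least $1-\varepsilon$, the point $x$ returned by the
algorithm of Theorem~\ref{t:cert} is contained in at least
\[
\Bigl(\frac{n}{2.2\,(d+1)}\Bigr)^{d+1}
\]
simplices.
\end{theorem}

\subsection{The method}

We put positive weights on the points and look at the simplices that
contain the weighted barycenter. We give each of them a mass equal to its
volume times the weights of its vertices. In the Gale dual, the total
mass becomes the volume of a convex polytope. This has two consequences
(Section~\ref{s:sample}). We can sample a simplex with probability
proportional to its mass, and the logarithm of the total mass is a convex
function of the logarithms of the weights. Minimizing this function,
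after subtracting a linear term, makes all points equally likely to be
vertices.

The function is not smooth, and its subgradients are available only by
sampling. We nevertheless need a balanced list of simplices whose
barycenters are exponentially close to each other. Section~\ref{s:balance}
obtains one by working through the scales one at a time, and
Section~\ref{s:alg} rounds the barycenters to a common point.

Several ingredients are classical. The correspondence between chambers
and Gale-dual triangulations is from \cite{bfs}. Volumes of polar
polytopes were expressed as sums over vertices by Filliman
\cite{filliman}, and they underlie the universal barrier of Nesterov and
Nemirovskii \cite{nn}. Balancing points by minimizing the logarithm of a
sum of determinants is the idea behind the Barthe--Forster scaling
\cite{barthe,forster}, whose decomposition version is used in
\cite{forsterdec}. In that scaling the sum runs over all bases, while we
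sum only over the simplices that contain the barycenter. The stability
notion in Section~\ref{s:balance} is an approximate form of Ekeland's
\cite{ekeland}, and averaging subgradients over a small neighborhood goes
back to Goldstein \cite{goldstein}.

\section{Sampling simplices that contain a barycenter}\label{s:sample}

In this section and the next one, the points $a_1,\dots,a_n\in\Q^d$ are
in general position. Put $\hat a_j=(1,a_j)\in\R^D$, and for a simplex $T$
let
\[
v_T=\bigl|\det(\hat a_j:j\in T)\bigr|>0.
\]
A point $y\in\R^d$ is \emph{generic} if it lies on no hyperplane spanned
by $d$ of the $a_j$. We write $\HH(y)$ for the set of simplices that
contain $y$.

For a weight vector $w\in\R^n_{>0}$, put $w^T=\prod_{j\in T}w_j$ and
\[
x(w)=\frac{\sum_jw_ja_j}{\sum_jw_j}.
\]
We call $w$ generic if $x(w)$ is generic. Define
\[
V_y(w)=\sum_{T\in\HH(y)}v_T\,w^T,\qquad
V(w)=\max_{y\text{ generic}}V_y(w).
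\]
The maximum is over finitely many polynomials. Each of them has
nonnegative coefficients and is homogeneous of degree $D$.

We now pass to the Gale transform (see \cite[Section~5.6]{matousek}).
Let $m=n-D$, and let $A$ be the $D\times n$ matrix with columns
$\hat a_j$. Let $B$ be a rational $m\times n$ matrix whose rows form a
basis of $\ker A$, and let $b_1,\dots,b_n\in\R^m$ be its columns. The
first row of $A$ consists of ones, so $\sum_jb_j=0$. Moreover, there is a
constant $\kappa>0$ such that
\begin{equation}\label{e:minors}
\bigl|\det(b_j:j\notin T)\bigr|=\kappa\,v_T
\qquad\text{for every simplex }T.
\end{equation}
Indeed, after row operations we have $A=(I\mid C)$ and
$B=(-C^{\top}\mid I)$, and complementary minors of these two matrices
agree up to sign.

Consider the polytope and the simplices
\[
K_w=\conv\{b_j/w_j:j\in[n]\},\qquad
\Delta_T(w)=\conv\bigl(\{0\}\cup\{b_j/w_j:j\notin T\}\bigr).
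\]
The $b_j$ span $\R^m$ and sum to zero, so the origin is interior to $K_w$.
Thus $\Delta_T(w)\subseteq K_w$ for every $T$. By \eqref{e:minors},
\begin{equation}\label{e:vol}
\vol\Delta_T(w)=\frac{\kappa}{m!\,w_1\cdots w_n}\cdot v_T\,w^T.
\end{equation}

\begin{lemma}\label{l:tile}
If $w$ is generic, then the facets of $K_w$ are exactly the sets
$\conv\{b_j/w_j:j\notin T\}$ with $T\in\HH(x(w))$. In particular, the
simplices $\Delta_T(w)$, $T\in\HH(x(w))$, triangulate $K_w$.
\end{lemma}

\begin{proof}
The map $z\mapsto t=w-B^{\top}z$ is a bijection from $\R^m$ to the set of
solutions of $At=Aw$. The inequality $z\cdot\xi\le1$ holds for all
$\xi\in K_w$ if and only if $t\ge0$, and it is tight at $b_j/w_j$ if and
only if $t_j=0$.

If this inequality defines a facet, then $t$ has at least $m$ zero
coordinates. So $t$ expresses $x(w)$ as a convex combination of at most
$D$ points. By genericity there are exactly $D$ of them, and they form a
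simplex $T\in\HH(x(w))$.

Conversely, every $T\in\HH(x(w))$ gives a solution $t\ge0$ with support
$T$. The corresponding inequality is tight exactly at the $m$ points
$b_j/w_j$, $j\notin T$. These are linearly independent by
\eqref{e:minors}, so they span a facet.
\end{proof}

The next lemma says that the barycenter is always a best point. It is the
source of all the convexity that we use.

\begin{lemma}\label{l:max}
If $w$ is generic, then $V(w)=V_{x(w)}(w)$.
\end{lemma}

\begin{proof}
Let $y$ be generic. If $y\notin\conv S$, then $V_y(w)=0$. Otherwise $y$
is interior to $\conv S$, and so $y=x(w')$ for some $w'\in\R^n_{>0}$. By
Lemma~\ref{l:tile} for $w'$, the cones $\cone\{b_j:j\notin T\}$ with
$T\in\HH(y)$ have disjoint interiors. Hence the simplices $\Delta_T(w)$,
$T\in\HH(y)$, have disjoint interiors, and they lie in $K_w$. Therefore
\[
\sum_{T\in\HH(y)}\vol\Delta_T(w)\le\vol K_w
=\sum_{T\in\HH(x(w))}\vol\Delta_T(w).
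\]
By \eqref{e:vol}, this is the inequality $V_y(w)\le V_{x(w)}(w)$.
\end{proof}

For generic $w$ we can thus define a probability distribution on
$\HH(x(w))$, together with its vector of marginals, by
\[
\mu_w(T)=\frac{v_T\,w^T}{V(w)},\qquad p(w)=\sum_T\mu_w(T)\,\one_T.
\]
Here $\one_T\in\{0,1\}^n$ is the indicator vector of $T$.

To sample from $\mu_w$ we use the random walk algorithm of Dyer, Frieze
and Kannan \cite{dfk} (also see \cite{ls}). It applies to convex bodies
with a membership test and with known inscribed and circumscribed balls,
and it depends polynomially on the logarithm of the ratio of their radii.
For polytopes these data come from linear programming, and the result is
as follows.

\begin{theorem}[\cite{dfk}]\label{t:dfk}
Let $K$ be a full-dimensional polytope, given as the convex hull of
rational points, and let $\eta,\zeta>0$. In time polynomial in the input
length, $1/\eta$ and $\log(1/\zeta)$, one can generate a random rational
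point that can be coupled with a uniform random point of $K$ so that the
two are within distance $\zeta$ with probability at least $1-\eta$.
\end{theorem}

\begin{lemma}\label{l:sample}
Given a rational generic $w$ and $\eta>0$, one can generate, in time
polynomial in the input length and $1/\eta$, a random member of
$\HH(x(w))$ whose distribution is within total variation distance $\eta$
of $\mu_w$.
\end{lemma}

\begin{proof}
Draw a point $\xi$ by applying Theorem~\ref{t:dfk} to $K_w$, with error
probability $\eta/2$. Find a vertex $z$ of the polar polytope
$\{z:z\cdot b_j\le w_j\text{ for all }j\}$ that maximizes $z\cdot\xi$, and
return $T=\{j:z\cdot b_j<w_j\}$. By Lemma~\ref{l:tile}, we always have
$T\in\HH(x(w))$, and a point $\xi$ interior to $\Delta_T(w)$ yields that
$T$. By \eqref{e:vol}, an exactly uniform $\xi$ would give the
distribution $\mu_w$.

There are at most $2^n$ simplices $\Delta_T(w)$, and their vertices have
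polynomial bit length. So we can choose $\zeta$, with $\log(1/\zeta)$
polynomial, such that the $\zeta$-neighborhood of their boundaries has
volume at most $(\eta/2)\vol K_w$. The lemma follows.
\end{proof}

\section{Balancing the weights}\label{s:balance}

Let $p^*=(D/n,\dots,D/n)$. We write $\|\cdot\|$ for the maximum norm, and
we apply $\exp$ and $\log$ to vectors coordinatewise. In this section we
prove the following:

\begin{proposition}\label{p:balance}
Given rational $\varepsilon,\sigma\in(0,1)$, one can compute, in time
polynomial in the input length, $1/\varepsilon$ and $\log(1/\sigma)$,
random generic weight vectors $w_{(1)},\dots,w_{(N)}$ and simplices
$T_i\in\HH(x(w_{(i)}))$ with the following properties.
\begin{itemize}
\item[\rm(a)] Always, $\|\log w_{(i)}-\log w_{(1)}\|\le\sigma$ for all $i$.
\item[\rm(b)] With probability at least $1-\varepsilon/2$,
\[
\Bigl\|\frac1N\sum_i\one_{T_i}-p^*\Bigr\|_1\le\varepsilon
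\qquad\text{and}\qquad
\Bigl\|\frac1N\sum_ip(w_{(i)})-p^*\Bigr\|_1\le\varepsilon.
\]
\end{itemize}
\end{proposition}

The logarithmic dependence on $1/\sigma$ is what we need. For example, on
the line, put $0.4n$ points near $-1$, another $0.4n$ near $1$, and the
remaining ones in a tiny cluster around $0$. A centerpoint must hit the
cluster, however small it is.

We study the function
\[
f(\theta)=\log V(e^\theta)-p^*\cdot\theta,\qquad\theta\in\R^n.
\]

\begin{lemma}\label{l:f}
The function $f$ is convex and $2n$-Lipschitz with respect to
$\|\cdot\|$. For generic $w$, the vector $p(w)-p^*$ is a subgradient of
$f$ at $\log w$. Moreover, one can compute an integer $\delta_0\ge1$,
polynomially bounded in the input length, with $f(0)-\inf f\le\delta_0$.
\end{lemma}

\begin{proof}
Each nonzero $V_y$ gives a convex, $D$-Lipschitz function
$\log V_y(e^\theta)$, and $\log V(e^\theta)$ is the maximum of these. If
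$w$ is generic, then by Lemma~\ref{l:max} the maximum at $\theta=\log w$
is attained by $y=x(w)$. The gradient of $\log V_{x(w)}(e^\theta)$ at this
$\theta$ is $p(w)$. This proves the first two statements.

Let $\Lambda$ be a polynomially bounded integer with
$|\log v_T|\le\Lambda$ for all $T$. Then $f(0)\le\Lambda+n$. Every simplex
contains a generic point, so $V(w)\ge v_Tw^T$ for all $T$. Let $T$ index
the $D$ largest coordinates of $\theta$. Then
$\sum_{j\in T}\theta_j\ge p^*\cdot\theta$, and so $f(\theta)\ge-\Lambda$.
We take $\delta_0=2\Lambda+n$.
\end{proof}

\paragraph{Parameters.}
Let $k$ be the smallest positive integer such that
$\delta_02^{-k}\cdot8(k+3)/\varepsilon^2\le\sigma/4$. For $0\le s\le k$
put
\[
\gamma=\frac{\varepsilon^2}{8(k+3)},\qquad
\delta_s=2^{-s}\delta_0,\qquad R_s=\frac{\delta_s}{\gamma},\qquad
N=\Bigl\lceil\frac{12n}{\gamma^2}\Bigr\rceil^2,\qquad
\omega=\frac{\gamma\delta_k}{16n}.
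\]
The numbers $k$, $1/\gamma$, $N$ and $\log(1/\omega)$ are polynomially
bounded, and $\omega\le R_k\le\sigma/4$.

\paragraph{Queries.}
To \emph{query} a rational point $\theta$ means to compute a rational
generic $w$ with $\|\log w-\theta\|\le\omega$, to draw $T$ from $\mu_w$,
and to return the vector $\one_T-p^*$.

Here is how to make $w$ generic. First approximate $e^\theta$, and then
add $\tau^j$ to the $j$th coordinate, for all $j$. For each set of $d$
points, the determinant of their vectors $\hat a_j$ together with $Aw$
becomes a nonzero polynomial in $\tau$, with coefficients of polynomial
bit length. So a sufficiently small $\tau>0$ of polynomial bit length is
not a root of any of these polynomials.

We will make $(k+1)N$ queries. We analyze them as if the samples came
exactly from $\mu_w$. Using Lemma~\ref{l:sample} with
$\eta=\varepsilon/(8(k+1)N)$ instead changes the probability of any event
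by at most $\varepsilon/8$.

By Lemma~\ref{l:f}, and since $\|p(w)-p^*\|_1\le2n$, the answer $g$ to the
query $\theta$ satisfies
\begin{equation}\label{e:subgrad}
f(u)\ge f(\theta)+(\E g)\cdot(u-\theta)-4n\omega
\qquad\text{for all }u\in\R^n.
\end{equation}

\paragraph{Descent in a cube.}
We use projected gradient steps in the form given by Zinkevich
\cite{zinkevich}. Let $Q=\{u:\|u-\theta\|\le R\}$, and let $\Pi$ be the
Euclidean projection onto $Q$. Start at $\theta_1=\theta$ and put
\[
\theta_{i+1}=\Pi\Bigl(\theta_i-\frac R{\sqrt N}\,g_i\Bigr),
\qquad i=1,\dots,N,
\]
where the $g_i$ are any vectors with $\|g_i\|_2\le2\sqrt n$. For $u\in Q$
we have
\[
\|\theta_{i+1}-u\|_2^2\le\|\theta_i-u\|_2^2
-\frac{2R}{\sqrt N}\,g_i\cdot(\theta_i-u)+\frac{4nR^2}N.
\]
Summing over $i$ and using $\|\theta_1-u\|_2^2\le nR^2$, we get
\begin{equation}\label{e:regret}
\frac1N\sum_{i=1}^Ng_i\cdot(\theta_i-u)\le\frac{3nR}{\sqrt N}
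\le\frac{\gamma^2R}4\qquad\text{for all }u\in Q.
\end{equation}

\medskip
Call a point $\theta$ \emph{$(\alpha,\delta)$-stable} if
\[
f(u)\ge f(\theta)-\alpha\|u-\theta\|-\delta\qquad\text{for all }u\in\R^n.
\]
Sampling errors prevent us from finding the minimum of $f$ to high
precision. But we can halve $\delta$ at the price of a small increase in
$\alpha$, and the cost of doing so does not depend on $\delta$:

\begin{lemma}\label{l:halve}
Let $0\le s<k$. Given an $(s\gamma,\delta_s)$-stable point $\theta$, we
can use $N$ queries to find a point $\bar\theta$ with
$\|\bar\theta-\theta\|\le R_s$ that is
$((s+1)\gamma,\delta_{s+1})$-stable with probability at least $1-\gamma$.
\end{lemma}

\begin{proof}
Write $\alpha=(s+1)\gamma\le1$, $\delta=\delta_s$ and $R=R_s$, and consider
the convex function
\[
h(u)=f(u)+\alpha\|u-\theta\|.
\]
Stability gives $h(u)\ge h(\theta)+\gamma\|u-\theta\|-\delta$. Since
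$\gamma R=\delta$, the function $h$ has a global minimum $u^*$ in the cube
$Q=\{u:\|u-\theta\|\le R\}$.

Run the descent in $Q$. Let $g_i$ be the answer to the query $\theta_i$,
plus $\alpha$ times a subgradient of $u\mapsto\|u-\theta\|$ at $\theta_i$.
The latter can be taken to be a signed coordinate vector, so
$\|g_i\|_2\le\sqrt n+1\le2\sqrt n$. By \eqref{e:subgrad},
\[
\E\bigl[h(\theta_i)-h(u^*)\bigr]\le
\E\bigl[g_i\cdot(\theta_i-u^*)\bigr]+4n\omega.
\]
Let $\bar\theta$ be the average of $\theta_1,\dots,\theta_N$. Convexity
and \eqref{e:regret} yield
\[
\E\bigl[h(\bar\theta)-h(u^*)\bigr]\le\frac{\gamma^2R}4+4n\omega
\le\frac{\gamma\delta}2.
\]
By Markov's inequality, $h(\bar\theta)\le h(u^*)+\delta/2$ with
probability at least $1-\gamma$. In that case, for every $u$,
\[
f(u)\ge f(\bar\theta)+\alpha\bigl(\|\bar\theta-\theta\|-\|u-\theta\|\bigr)
-\frac\delta2\ge f(\bar\theta)-\alpha\|u-\bar\theta\|-\frac\delta2.
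\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:balance}]
The origin is $(0,\delta_0)$-stable by Lemma~\ref{l:f}. Starting there,
run the procedure of Lemma~\ref{l:halve} for $s=0,\dots,k-1$, and call the
resulting point $\theta$. It is $(k\gamma,\delta_k)$-stable, except with
probability at most $k\gamma\le\varepsilon/8$.

Now run one more descent, in the cube with center $\theta$ and $R=R_k$.
This time $g_i=\one_{T_i}-p^*$ is simply the answer to the query
$\theta_i$. We output the simplices $T_i$ and the weight vectors $w_{(i)}$
used in these $N$ queries. Since
$\|\log w_{(i)}-\theta\|\le R+\omega\le\sigma/2$, property (a) holds.

For (b), condition on $\theta$ and assume that it is stable. Let $\bar g$
be the average of the $g_i$. Inequality \eqref{e:regret} holds for all $u$
in the cube simultaneously, so we may take $u=\theta-R\sign(\bar g)$. This
gives
\[
R\|\bar g\|_1\le\frac{\gamma^2R}4-\frac1N\sum_ig_i\cdot(\theta_i-\theta).
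\]
By \eqref{e:subgrad}, stability, and $\delta_k=\gamma R$, we have
\[
\E\bigl[g_i\cdot(\theta_i-\theta)\bigr]
\ge\E\bigl[f(\theta_i)-f(\theta)\bigr]-4n\omega
\ge-k\gamma R-\gamma R-\frac{\gamma^2R}4.
\]
Hence $\E\|\bar g\|_1\le(k+2)\gamma$.

The vectors $\one_{T_i}-p(w_{(i)})$ are martingale differences, each with
expected squared Euclidean length at most $D$. So their average has
expected $\|\cdot\|_1$-norm at most $\sqrt{nD/N}\le\gamma$. It follows
that each of the two norms in (b) has expectation at most
$(k+3)\gamma=\varepsilon^2/8$, and exceeds $\varepsilon$ with probability
at most $\varepsilon/8$. Adding the probability that $\theta$ is not
stable and the error of the sampler, we get a failure probability of at
most $\varepsilon/2$.

It remains to bound the running time. Whatever the random choices, all
queried points have norm at most $\sum_sR_s\le2\delta_0/\gamma$, which is
polynomial. The projection $\Pi$ only truncates coordinates, and $\sqrt N$
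is an integer, so all queried points are rational. Each of the $k+1$
descents multiplies their common denominator by a number of polynomial bit
length. Thus the queried points and the weights have polynomial bit
length, and every query takes polynomial time.
\end{proof}

\section{The algorithm for Theorem~\ref{t:cert}}\label{s:alg}

We now drop the general position assumption. After scaling, the points
$a_j$ have integer coordinates and $\|a_j\|\le2^L$, where $L$ is
polynomial in the input length. Decreasing $\varepsilon$ if necessary, we
assume that $\varepsilon\le1/(100n)$.

We need to turn a point that is very close to many simplices into a point
that lies in all of them. This is a standard use of simultaneous
Diophantine approximation; compare \cite[Chapter~6]{gls}.

\begin{lemma}\label{l:round}
One can compute $\rho\in(0,1)$, with $\log(1/\rho)$ polynomial in $d$ and
$L$, that has the following property. Given $y\in\Q^d$, one can find in
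polynomial time a point $x\in\Q^d$ that is contained in every simplex $T$
for which $\conv\{a_j:j\in T\}$ is within $\|\cdot\|$-distance $\rho$
of~$y$.
\end{lemma}

\begin{proof}
Each polytope $\conv\{a_j:j\in T\}$, full-dimensional or not, is defined
by inequalities $c\cdot x\le\beta$ with $c\in\Z^d$, $\beta\in\Z$ and
$\|c\|_1\le M$. Here $M$ is an explicit integer with $\log M$ polynomial
in $d$ and $L$ \cite[Theorem~10.2]{schrijver}. Put $q_0=2^{d^2}(3M)^d$ and
$\rho=1/(3Mq_0)$.

The algorithm of Lenstra, Lenstra and Lov\'asz
\cite[Proposition~1.39]{lll} finds, in polynomial time, an integer $q$ and
a vector $z\in\Z^d$ with
\[
1\le q\le q_0,\qquad\|qy-z\|\le\frac1{3M}.
\]
Let $x=z/q$. If one of our inequalities $c\cdot x\le\beta$ holds at some
point within distance $\rho$ of $y$, then
\[
c\cdot z-q\beta=c\cdot(z-qy)+q(c\cdot y-\beta)\le\tfrac13+qM\rho\le\tfrac23.
\]
The left-hand side is an integer, so $c\cdot x\le\beta$.
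\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cert}]
The algorithm has four steps.

\begin{enumerate}
\item Put $a'_j=a_j+\tau(j,j^2,\dots,j^d)$. For every simplex $T$, the
determinant of the vectors $(1,a'_j)$, $j\in T$, is a polynomial in $\tau$
with integer coefficients of polynomial bit length. Its coefficient of
$\tau^d$ is a Vandermonde determinant, and so it is nonzero. We can
therefore choose $\tau>0$ of polynomial bit length such that the $a'_j$
are in general position and $\|a'_j-a_j\|\le\rho/2$ for all $j$.

\item Apply Proposition~\ref{p:balance} to the points $a'_j$, with
$\sigma=\min\{2^{-L-4}\rho,\,1/250\}$. Let $y_i=x(w_{(i)})$ be the
resulting barycenters of the $a'_j$.

\item If some $j$ belongs to more than $(D/n+\varepsilon)N$ of the
simplices $T_i$, go back to step~2.

\item Apply Lemma~\ref{l:round} to $y_1$, and return the resulting point
$x$ together with $T_1,\dots,T_N$.
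\end{enumerate}

The test in step~3 is passed with probability at least
$1-\varepsilon/2$, so the expected running time is polynomial. The second
condition of the theorem holds because of this test.

By Proposition~\ref{p:balance}(a), the normalized weights of $w_{(i)}$ and
$w_{(1)}$ differ by factors of at most $e^{2\sigma}$. Hence
\[
\|y_i-y_1\|\le(e^{2\sigma}-1)\,2^{L+1}\le4\sigma\cdot2^{L+1}\le\rho/2.
\]
If $y_i\in\conv\{a'_j:j\in T\}$, then $\conv\{a_j:j\in T\}$ is within
distance $\rho$ of $y_1$. So Lemma~\ref{l:round} shows the following:
\begin{equation}\label{e:all}
\text{every simplex in the support of some $\mu_{w_{(i)}}$ contains $x$.}
\end{equation}
Here $\mu_{w_{(i)}}$ refers to the perturbed points, and containment
refers to the original ones. In particular, every $T_i$ contains $x$.
\end{proof}

\section{Stabbing many simplices}\label{s:many}

In this section we prove Theorem~\ref{t:sel}. By \eqref{e:all}, it is
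enough to show that the average of the distributions $\mu_{w_{(i)}}$ has a
large support, and we do so by estimating its entropy. The following lemma
concerns points in general position, as in Section~\ref{s:sample}.

\begin{lemma}\label{l:spread}
For every $w\in\R^n_{>0}$ there is $\lambda\in\R^n_{>0}$ with
$\sum_j\lambda_j=D$ such that
\[
\frac{v_T\,w^T}{V(w)}\le\Bigl(\frac{4\pi}e\Bigr)^{D/2}\lambda^T
\qquad\text{for every simplex }T.
\]
\end{lemma}

\begin{proof}
We put the vectors $w_j\hat a_j$ in Lewis position \cite{lewis}. That is,
we choose a linear map $\Phi$ that maximizes $|\det\Phi|$ subject to
$\sum_j\|\Phi w_j\hat a_j\|_2\le D$. Write $\Phi w_j\hat a_j=\lambda_ju_j$,
where $\lambda_j>0$ and $u_j$ is a unit vector. The Lagrange conditions
give
\[
\sum_j\lambda_j=D,\qquad\sum_j\lambda_ju_ju_j^{\top}=I.
\]
Let $U_T$ be the matrix with columns $u_j$, $j\in T$, and put
$W=|\det\Phi|\,V(w)$. By Hadamard's inequality,
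\[
\frac{v_T\,w^T}{V(w)}=\frac{\lambda^T|\det U_T|}W\le\frac{\lambda^T}W.
\]
So it suffices to prove that $W\ge(e/4\pi)^{D/2}$.

By the definition of $V$ as a maximum, almost every $z\in\R^D$ satisfies
\[
\sum_{T:\ z\in\cone\{u_j:\,j\in T\}}\lambda^T|\det U_T|\le W.
\]
Let $\bar u=\sum_j\lambda_ju_j$, and integrate this inequality against the
Gaussian density
$\varphi(z)=(4\pi)^{-D/2}\exp(-\|z-\bar u\|_2^2/4)$. Substituting
$z=U_Tt$ in each cone, we obtain
\begin{equation}\label{e:gauss}
W\ge\sum_T\lambda^T(\det U_T)^2\int_{\R^T_{\ge0}}\varphi(U_Tt)\,dt.
\end{equation}

By the Cauchy--Binet formula, the numbers $\lambda^T(\det U_T)^2$ sum to
$1$. Choose $T$ at random with these probabilities, let $t_j$, $j\in T$,
be independent exponential variables of mean $1$, and put $Z=U_Tt$. The
right-hand side of \eqref{e:gauss} equals
$\E[\varphi(Z)\exp(\sum_jt_j)]$. Jensen's inequality then gives
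\begin{equation}\label{e:jensen}
\log W\ge D-\frac D2\log(4\pi)-\frac14\,\E\|Z-\bar u\|_2^2.
\end{equation}

The random set $T$ is determinantal, with the projection kernel
$\sqrt{\lambda_j\lambda_l}\,(u_j\cdot u_l)$; see \cite{lyons}. This means
that $\Pr[j\in T]=\lambda_j$, and that
$\Pr[j,l\in T]=\lambda_j\lambda_l\bigl(1-(u_j\cdot u_l)^2\bigr)$ for
$j\ne l$. Consequently,
\[
\E\Bigl\|\sum_{j\in T}u_j-\bar u\Bigr\|_2^2
=\sum_j\lambda_j-\sum_{j,l}\lambda_j\lambda_l(u_j\cdot u_l)^3
=D-\Bigl\|\sum_j\lambda_ju_j^{\otimes3}\Bigr\|_2^2\le D.
\]
The variables $t_j$ have variance $1$, and so they add exactly $D$ to
this quantity. Thus $\E\|Z-\bar u\|_2^2\le2D$, and \eqref{e:jensen} yields
$\log W\ge\frac D2\log(e/4\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sel}]
Each execution of step~2 satisfies Proposition~\ref{p:balance}(b) with
probability at least $1-\varepsilon/2$, and an execution that satisfies it
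passes the test in step~3. So the accepted execution violates (b) with
probability at most $(\varepsilon/2)/(1-\varepsilon/2)\le\varepsilon$.
Suppose that it satisfies (b).

Let $\bar\mu=\frac1N\sum_i\mu_{w_{(i)}}$, and let $\bar p$ be its vector
of marginals. Then $\sum_j\bar p_j=D$, and
$\bar p_j\le D/n+\varepsilon\le1.01\,D/n$ for every $j$.

Take $\lambda$ from Lemma~\ref{l:spread}, applied to the perturbed points
and to $w_{(1)}$. The function $V$ is monotone and homogeneous of degree
$D$. So Proposition~\ref{p:balance}(a) implies that
\[
\bar\mu(T)\le C^D\lambda^T\quad\text{for all }T,\qquad\text{where }
C=e^{2\sigma}\sqrt{4\pi/e}<2.17.
\]
The entropy of $\bar\mu$ therefore satisfies
\[
H(\bar\mu)\ge-D\log C-\sum_j\bar p_j\log\lambda_j
\ge-D\log C-\sum_j\bar p_j\log\bar p_j
\ge D\log\frac n{1.01\,CD}.
\]
The middle step is Gibbs' inequality, which applies because $\bar p$ and
$\lambda$ have the same sum. The support of $\bar\mu$ has at least
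$e^{H(\bar\mu)}\ge(n/(2.2D))^D$ members, and all of them contain $x$ by
\eqref{e:all}.
\end{proof}

\section{Discussion}

The running time of our algorithm is a polynomial of large degree, and we
have made no attempt to reduce it. Two questions seem more basic. The
first is whether randomness is needed; we use it only to sample from the
polytopes $K_w$. The second is whether the number of arithmetic operations
can be made independent of the bit length. At present the bit length
enters through $\delta_0$ and through the number $k$ of scales.

We also do not know whether a polynomial-time algorithm can bring the
constant $2.2$ of Theorem~\ref{t:sel} down to $1$, which would match the
upper bound of \cite{bmn}.

\subsection{Centerpoints of measures}

Halfspaces in $\R^d$ have VC-dimension $d+1$. Hence, with probability at
least $0.99$, a sample of $O(d/\varepsilon^2)$ points from a probability
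measure $\nu$ approximates the measure of every halfspace to within
$\varepsilon$. Applying Theorem~\ref{t:main} to the sample, we obtain a
point such that every closed halfspace containing it has $\nu$-measure at
least $1/(d+1)-\varepsilon$. The expected time is polynomial in $d$,
$1/\varepsilon$ and the bit length of the samples.

\subsection{From centerpoints to Tverberg partitions}

Tverberg's theorem \cite{tverberg} gives $\lceil n/(d+1)\rceil$
\emph{disjoint} subsets of $S$ whose convex hulls have a common point.
Theorem~\ref{t:cert} is an algorithmic version of its fractional
relaxation, in which the simplices may overlap as long as they do so
evenly. Our method does not produce the partition itself, and it does not
solve the closely related colorful Carath\'eodory problem \cite{mmss}.

The obstacle is in the sampling step. Color constraints single out a part
of the triangulation of Lemma~\ref{l:tile}. This part need not be convex,
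and it can occupy an exponentially small fraction of $K_w$, so
Theorem~\ref{t:dfk} no longer helps. It would be very interesting to find
a way to sample from it.

\end{document}
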